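\documentclass[10pt]{article}
\usepackage{enumerate,amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\overline{\mathbb{D}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\id}{\operatorname{id}}
\newtheorem{theorem}{Theorem}
\newtheorem*{thm}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{corollary}{Corollary}

\begin{document}
\title{Proper holomorphic immersions of Stein manifolds\\ in the optimal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a Stein manifold of dimension $n$ and let $N>n$. We prove that every holomorphic immersion $X\to\C^N$ can be approximated by proper ones. It follows that every Stein manifold of dimension $n\ge2$ immerses properly in $\C^{[3n/2]}$, which is optimal for every $n$, and that every parallelizable one immerses properly in $\C^{n+1}$. We also prove that the ball and the polydisk of $\C^n$ embed properly in $\C^{n+2}$.
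\end{abstract}

\section{Introduction}
One of the oldest questions about Stein manifolds is how large an affine space must be in order to accommodate them. By the work of Remmert, Narasimhan \cite{Na} and Bishop \cite{Bi}, a Stein manifold of dimension $n$ has a proper holomorphic map into $\C^{n+1}$, a proper immersion into $\C^{2n}$, and a proper embedding into $\C^{2n+1}$. Forster \cite{Fo} found, for each $n\ge 2$, a Stein manifold which neither immerses in $\C^{[3n/2]-1}$ nor embeds properly in $\C^{[3n/2]}$. The best general result in the positive direction is the following.

\begin{thm}[Eliashberg--Gromov \cite{EG}, Sch\"urmann \cite{Sc}]
A Stein manifold of dimension $n\geq 2$ immerses properly in $\C^{[(3n+1)/2]}$ and embeds properly in $\C^{[3n/2]+1}$.
\end{thm}

Two problems remain (see \cite[Chapter 9]{F1} and \cite{F2} for background). First, for odd $n\geq 3$ the bounds for proper immersions differ by one, so the optimal dimension is not determined. Second, the theorem takes no account of the topology of the manifold. If properness is dropped, Gromov and Eliashberg \cite{GE} showed that the only obstruction to an immersion of positive codimension lies in the tangent bundle. For proper immersions we know of no such result, even for the ball when $n\ge3$. For instance, the proper maps of codimension one constructed by Dor \cite{Do} are not asserted to be immersions, and the immersions of \cite{DF} require $N\ge 2n$.

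In this paper we solve both problems by showing that properness never costs a dimension, once the codimension is positive (Theorem \ref{th:imm} and Corollaries \ref{co:h}, \ref{co:opt}).

\begin{thmA}
Let $X$ be a Stein manifold of dimension $n$ and let $N>n$. Every holomorphic immersion $X\to\C^N$ is a limit, uniformly on compact sets, of proper holomorphic immersions. In particular, $X$ immerses properly in $\C^{[3n/2]}$ if $n\ge2$, and in $\C^{n+1}$ if $X$ is parallelizable.
\end{thmA}

A related construction gives embeddings of the classical domains in a codimension which does not grow with $n$ (Theorem \ref{th:emb} and Corollary \ref{co:ball}).

\begin{thmB}
The ball and the polydisk of $\C^n$, and all products of balls of total dimension $n$, admit proper holomorphic embeddings into $\C^{n+2}$.
\end{thmB}

For $n\geq4$ this improves the bound $[3n/2]+1$, which to our knowledge was the best available for these domains. The trivial lower bound is $n+1$. We do not decide whether it is attained by embeddings when $n\geq 2$.

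Our method resembles the construction of proper minimal disks in convex bodies by Mart\'{\i}n and Morales \cite{MM}. They push the boundary outwards by means of Runge functions, which are under no control on part of the surface. This does no harm, because the functions enter through a L\'opez-Ros transformation. Such a transformation always produces an immersion and it preserves a coordinate, so the deformation is parallel to a supporting plane of the convex body. Here the convex bodies are polydisks. Lemma \ref{lem:def} takes the place of the L\'opez-Ros transformation: it adds a Runge function to one coordinate of an immersion, preserves the other coordinates, and creates no singular point.

Lemma \ref{lem:push} is the main step towards Theorem A. Its proof pushes a boundary away, one small piece at a time, and each push has two stages. In the first, Lemma \ref{lem:def} makes the last coordinate large on the piece. In the second, an automorphism of $\C^N$ transfers this gain to the other coordinates, so that the last one can be used again. Lemma \ref{lem:aut} is the main step towards Theorem B. There each deformation preserves one coordinate, and that coordinate provides the direction of the next deformation.

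Several ingredients are borrowed. Changing one coordinate at a time is the method of \cite{GE}, and the right inverse in Lemma \ref{lem:def} is an instance of Gromov's algebraic solution of underdetermined equations \cite[\S2.3.8]{Gr}. The argument with roots of unity in Claim \ref{cl:merge}, and the passage from almost proper to proper maps, are adapted from Bishop \cite{Bi}. Our automorphisms are of the shift-like type studied in \cite{BP}. The use of compositions of shears to embed the disk goes back to Stehl\'e \cite{St}; see also \cite{Gl}. The pairs of lacunary polynomials in Claim \ref{cl:pair} follow \cite{RU,AD}.

\section{Preliminaries and Notation}
We write $\|\cdot\|$ for the maximum norm of $\C^k$ and $\D_r=\{\zeta\in\C:|\zeta|\le r\}$. Manifolds are connected and of positive dimension. A map into $\C^N$ is often written as $f=(x,t)$, where $x=(f_1,\dots,f_{N-1})$ and $t=f_N$.

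\subsection{Stein manifold background}
Let $X$ be Stein. A compact set will be called \emph{convex} if it is $\cO(X)$-convex. Convex sets exhaust $X$, and each has a basis of convex neighborhoods. We use the Oka-Weil theorem and Cartan's Theorem B \cite{Ho} freely.

Let $g:X\to\C^k$ be holomorphic and let $Q\subset\C^k$ be compact and polynomially convex. If $K$ is convex, then so is $K\cap g^{-1}(Q)$. Moreover, \emph{every compact, relatively open subset $E$ of $g^{-1}(Q)$ is convex}. Indeed, $E$ is open and closed in its hull $\widehat E\subset g^{-1}(Q)$. Approximating the function equal to $0$ near $E$ and to $1$ near $\widehat E\setminus E$, we find that $\widehat E=E$.

The following result is needed only for the corollaries.

\begin{theorem}[\cite{GE}, {\cite[\S2.1.5]{Gr}}]\label{th:GE}
Let $X$ be Stein and $N>\dim X$. If there are $N$ continuous $(1,0)$-forms which span the complex cotangent space at each point, then $X$ admits a holomorphic immersion into $\C^N$.
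\end{theorem}

\subsubsection{The shift automorphisms}
For $m\geq1$ put
$$\sigma_m(y_1,\dots,y_k)=(y_1+y_2^m,\ \dots,\ y_{k-1}+y_k^m,\ y_k).$$
This map is triangular, hence an automorphism of $\C^k$. As $m\to\infty$, both $\sigma_m$ and $\sigma_m^{-1}$ tend to the identity uniformly on $\C\times\D_r^{\,k-1}$, for every $r<1$.

\subsection{Background on continua}
A \emph{continuum} is a nonempty compact connected set. We need three facts about a compact metric space $S$ (see \cite{Nad}).
\begin{enumerate}[({T}1)]
\item Every sequence of continua in $S$ has a subsequence converging to a continuum in the Hausdorff metric.
\item If no continuum meets both of the closed sets $L,A\subset S$, then $S$ is the disjoint union of two compact sets, one containing $L$ and the other $A$.
\item If $U$ is open and a continuum $C$ is not contained in $\overline U$, then every component of $C\cap\overline U$ meets $\partial U$.
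\end{enumerate}

\subsection{Model domains}
Given $k\ge0$ and $a_1,\dots,a_k>0$, let
$$\mathcal E=\{(\tau,\zeta)\in\C\times\C^k:\re\tau>S(\zeta)\},\qquad S(\zeta)=|\zeta_1|^{a_1}+\dots+|\zeta_k|^{a_k}.$$
The formulas $z_0=\frac{1-\tau}{1+\tau}$ and $z_i=\zeta_i\bigl(\frac2{1+\tau}\bigr)^{2/a_i}$ map $\mathcal E$ biholomorphically onto $\{|z_0|^2+\sum_i|z_i|^{a_i}<1\}$. This is a ball when all $a_i=2$, and a disk when $k=0$. A \emph{model domain} is a finite product of domains of the form $\mathcal E$.

\section{Preliminary Lemmas}
The theorems rest on three lemmas. The first is also used in the proof of the second, while the third is independent of them. In the first two, $X$ is a Stein manifold and $N>\dim X$.

\begin{lemma}\label{lem:def}
Let $f=(x,t):X\to\C^N$ be a holomorphic immersion such that $x$ has discrete fibers. Let $K$ be convex, let $\chi$ be a locally constant function near $K$, and let $\varepsilon>0$. Then there is $\psi\in\cO(X)$ such that:
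\begin{enumerate}[\rm({a.}1)]
\item $|\psi-\chi|<\varepsilon$ on $K$;
\item $d\psi$ vanishes on $\ker dx$ at every point of $X$.
\end{enumerate}
In particular, $(x,t+\psi)$ is an immersion.
\end{lemma}

\begin{lemma}\label{lem:push}
Let $f:X\to\C^N$ be a holomorphic immersion, $L$ a convex set, $R>\max_L\|f\|$ and $\varepsilon>0$. Then there are a holomorphic immersion $\tilde f=(\tilde x,\tilde t):X\to\C^N$ and an open set $P$, with $L\subset P\Subset X$, such that:
\begin{enumerate}[\rm({b.}1)]
\item $\|\tilde f-f\|<\varepsilon$ on $L$;
\item $\|\tilde x\|>R$ on $\partial P$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:aut}
Let $X\subset\C^n$ be a model domain, $L\subset X$ a compact set, and $T,R,\varepsilon>0$. Then there are an automorphism $\theta$ of $\C^n\times\C$ and a compact set $L'\subset X$ such that:
\begin{enumerate}[\rm({c.}1)]
\item $\|\theta-\id\|<\varepsilon$ and $\|\theta^{-1}-\id\|<\varepsilon$ on $L\times\D_T$;
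\item $\|\theta(z,0)\|>R$ for every $z\in\C^n\setminus L'$.
\end{enumerate}
\end{lemma}

\subsection{Proof of Lemma \ref{lem:def}}
By Theorem B of Cartan, the injective bundle map $df:TX\to X\times\C^N$ has a holomorphic left inverse. Let $V$ be the vector field which this inverse assigns to the last basis vector of $\C^N$, and put
$$h_i=Vf_i\quad(i<N),\qquad h_N=Vt-1.$$
Suppose that $0\ne\xi\in\ker dx_p$. Then $\xi=dt(\xi)V(p)$ and $dt(\xi)\ne0$, so all the $h_i$ vanish at $p$. Hence (a.2) holds as soon as
\begin{equation}\label{eq:sol}
V\psi=\sum_{i=1}^N h_ib_i
\end{equation}
for some holomorphic functions $b_i$. We call such a tuple $(\psi,b)$ a \emph{solution}. Note that $(\chi,0)$ is a solution near $K$.

The functions $V^sh_i$, with $s\ge0$ and $1\le i\le N$, have no common zero. Otherwise all the $h_i$ would vanish along the integral curve $\gamma$ of $V$ through that point. We would get $(t\circ\gamma)'=1$ and $(x\circ\gamma)'=0$, so $\gamma$ would be a nonconstant curve in a fiber of $x$.

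Let $K_1\subset K_2$ be convex. Finitely many of the $V^sh_i$ have no common zero on a Stein neighborhood $\Omega$ of $K_2$. Thus there is a finite sum $\sum c_{is}V^sh_i=1$ with $c_{is}\in\cO(\Omega)$. Multiply it by $g\in\cO(\Omega)$, and apply to each term the identity
$$u\,V^sh=V\Bigl(\sum_{r=0}^{s-1}(-1)^r\,V^ru\cdot V^{s-1-r}h\Bigr)+(-1)^s\,h\,V^su,\qquad u=c_{is}g.$$
We obtain linear holomorphic differential operators $A,B_1,\dots,B_N$ on $\Omega$ with
\begin{equation}\label{eq:inv}
g=V(Ag)+\sum_i h_i\,B_ig\qquad\text{for all }g\in\cO(\Omega).
\end{equation}

Now let $(\psi,b)$ be a solution near $K_1$. Approximate it, uniformly on a fixed neighborhood of $K_1$, by a tuple $(\psi',b')$ of functions holomorphic on $X$. The error $g=V\psi'-\sum h_ib_i'$ is then as small as we like near $K_1$. By \eqref{eq:inv}, the functions
$$\psi''=\psi'-Ag,\qquad b_i''=b_i'+B_ig$$
form a solution on $\Omega$. By the Cauchy estimates, it is as close as we like to $(\psi,b)$ on $K_1$.

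Starting with $(\chi,0)$, repeat this step along an exhaustion of $X$ by convex sets, with errors of sum less than $\varepsilon$. The limit satisfies \eqref{eq:sol} on $X$, and also (a.1). Finally, $d(t+\psi)=dt$ on $\ker dx$, so $(x,t+\psi)$ is an immersion. \qed

\subsection{Proof of Lemma \ref{lem:push}}
We may assume that $\max_L\|f\|+\varepsilon<R$. Fix a convex set $W$ containing $L$ in its interior. Let $A\subset W$ be compact and let $g:X\to\C^k$ be holomorphic. We say that $g$ \emph{isolates $L$ from $A$ at level $r$} if $\|g\|<r$ on $L$ and no continuum in $W\cap\{\|g\|\le r\}$ meets both $L$ and $A$. By (T1), this property persists when $g$ is changed slightly on $W$.

Our aim is to make the first $N-1$ coordinates isolate $L$ from $\partial W$. We need two claims.

\begin{claim}\label{cl:gen}
Let $g:X\to\C^N$ be a holomorphic immersion. For almost every $M\in GL_N(\C)$, each map obtained by deleting one coordinate of $M\circ g$ has discrete fibers.
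\end{claim}
\begin{proof}
It is enough to show that, for almost every $v\in\C^N$, the projection of $g$ along $v$ has discrete fibers. A fiber which is not discrete contains a curve, and $g$ maps it onto a piece of a line parallel to $v$.

Since $\dim X<N$, we can cover $X$ by countably many open sets $U$ such that $g(U)$ lies in the zero set of a holomorphic function $h\not\equiv0$ on a ball $B\subset\C^N$. For each of them consider the analytic set
$$\Lambda=\{(y,v)\in B\times\C^N: h(y+sv)=0\text{ for all small }s\in\C\}.$$
We must show that its projection to the second factor has measure zero. If not, then Sard's theorem, applied to the strata of $\Lambda$, gives a holomorphic map $y(v)$ on an open set with $(y(v),v)\in\Lambda$. The Jacobian $\det(Dy(v)+sI)$ is a monic polynomial in $s$. So, for a suitable small $s$, the map $v\mapsto y(v)+sv$ is open near a given point. Its values lie in $\{h=0\}$, a contradiction.
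\end{proof}

\begin{claim}\label{cl:merge}
Suppose that $g:X\to\C^N$ isolates $L$ from $A$ at level $r$, and that $(g_2,\dots,g_N)$ has discrete fibers. Let $\max_L\|g\|<r'<\rho<r$ and put $g^m=\rho\,\sigma_m(g/\rho)$. Then $g^m\to g$ uniformly on $L$. For large $m$, the first $N-1$ coordinates of $g^m$ isolate $L$ from $A$ at level $r'$.
\end{claim}
\begin{proof}
After rescaling, $\rho=1$. The convergence on $L$ is clear. Suppose that, for infinitely many $m$, there is a continuum $C_m\subset W$ which meets $L$ and $A$, and on which
\begin{equation}\label{eq:chain}
|g_i+g_{i+1}^{\,m}|\le r',\qquad i=1,\dots,N-1;
\end{equation}
here $g_{i+1}^{\,m}$ is the $m$-th power of $g_{i+1}$. We pass to subsequences without further mention.

By (T1), the $C_m$ converge to a continuum $C$ which meets $L$ and $A$. So $C$ contains a point $p$ with $\|g(p)\|>r$. Since $g$ is bounded on $W$, \eqref{eq:chain} gives $|g_2|,\dots,|g_N|\le1$ on $C$. Hence $|g_1(p)|>r$. Choose a small coordinate ball $U$ about $p$, with $\overline U\cap L=\emptyset$, such that $g_1(\overline U)$ lies in a closed disk at distance greater than $r'$ from $0$. By (T3), there are continua $C_m'\subset C_m\cap\overline U$ which meet $\partial U$ and contain points tending to $p$.

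Suppose, for some $i<N$, that the sets $g_i(C_m')$ lie in a fixed closed disk at distance greater than $r'$ from $0$. This is true for $i=1$. By \eqref{eq:chain}, the $m$-th power of $g_{i+1}$ maps $C_m'$ into a fixed closed disk $D$ which omits $0$. The set $\{\zeta:\zeta^m\in D\}$ has $m$ components. Each has diameter $O(1/m)$ and lies within $O(1/m)$ of the unit circle. Since $C_m'$ is connected, the sets $g_{i+1}(C_m')$ converge to a single point of modulus $1>r'$. In particular, our supposition holds for $i+1$.

By induction, $g_2,\dots,g_N$ are all constant on a limit of the $C_m'$. This limit is a continuum joining $p$ to $\partial U$, which contradicts the discreteness of the fibers.
\end{proof}

Given $p\in\partial W$, choose $u\in\cO(X)$ with $|u|<1$ on $L$ and $u(p)=3$. The sets $\beta=W\cap\{|u|\le1\}$ and $\alpha=W\cap\{|u-3|\le1\}$ are disjoint, their union is convex, and $L\subset\beta$. By compactness we get pairs $(\beta_j,\alpha_j)$, $j=1,\dots,J$, of this kind with $\partial W\subset\alpha_1\cup\dots\cup\alpha_J$. Put $A_0=\emptyset$ and $A_j=\alpha_1\cup\dots\cup\alpha_j$, and fix $r_0>r_1>\dots>r_J=R$.

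We construct holomorphic immersions $f^j=(x^j,t^j):X\to\C^N$, $j=0,\dots,J$, such that:
\begin{enumerate}[({A}1$_j$)]
\item $\|f^j-f\|<\varepsilon$ on $L$;
\item $x^j$ isolates $L$ from $A_j$ at level $r_j$.
\end{enumerate}
Take $f^0=f$, and assume that $f^j$ has been constructed for some $j<J$.

\subsubsection{The first deformation stage}
Both properties are stable under small changes. By Claim \ref{cl:gen}, we may therefore assume that $x^j$ has discrete fibers. Apply Lemma \ref{lem:def} with $K=\beta_{j+1}\cup\alpha_{j+1}$, taking $\chi=0$ near $\beta_{j+1}$ and $\chi$ equal to a large constant near $\alpha_{j+1}$. We obtain an immersion $g=(x^j,t^j+\psi)$ with
$$\|g-f\|<\varepsilon\ \text{ on }L,\qquad |t^j+\psi|>r_j\ \text{ on }\alpha_{j+1}.$$
A continuum in $W\cap\{\|g\|\le r_j\}$ misses $\alpha_{j+1}$. If it meets $L$, it also misses $A_j$, because $x^j$ has been preserved. Thus $g$ isolates $L$ from $A_{j+1}$ at level $r_j$.

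\subsubsection{The second deformation stage}
Using Claim \ref{cl:gen} again, we may assume that $(g_2,\dots,g_N)$ has discrete fibers. Apply Claim \ref{cl:merge} with $r=r_j$ and $r'=r_{j+1}$, and let $f^{j+1}=g^m$ for a large $m$. This map is $g$ followed by an automorphism of $\C^N$, so it is an immersion. It satisfies (A1$_{j+1}$) and (A2$_{j+1}$).

\subsubsection{Defining the set $P$}
Let $\tilde f=f^J$, so that (b.1) holds. By (A2$_J$) and (T2), the set $W\cap\{\|\tilde x\|\le R\}$ is the disjoint union of compact sets $S_0$ and $S_1$, with $L\subset S_0$ and $S_0\cap\partial W=\emptyset$. Let $P$ be an open neighborhood of $S_0$ whose closure lies in $W\setminus S_1$. Then $\partial P$ lies in $W$ and misses $S_0\cup S_1$, which is (b.2). \qed

\subsection{Proof of Lemma \ref{lem:aut}}
For a polydisk, a rescaled shift automorphism does the job. We reduce the general case to this one by a polynomial map $\Phi$ whose sublevel set $\{\|\Phi\|\le 1\}$ nearly fills $X$. The difficulty is that $\Phi$ must be a limit of automorphisms in only one more variable.

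\subsubsection{Maps which lift to automorphisms}
A polynomial map $\Phi:\C^n\to\C^n$ is \emph{elementary} if $\Phi(z)=\Psi(z,0)$ for a polynomial map $\Psi:\C^n\times\C\to\C^n$ with the following properties:
\begin{enumerate}[({B}1)]
\item $(z,w)\mapsto(\Psi(z,w),z_l)$ is an automorphism of $\C^{n+1}$, for some index $l$;
\item there is $c\in(0,1]$ such that $\|\Psi(z,w)\|\ge c\|z\|$ whenever $\|z\|\ge1/c$ and $|w|\le c\|z\|$.
\end{enumerate}
A nonconstant polynomial $p$ in one variable is elementary: take $\Psi=p(z)+w$. The Cartesian product of an elementary map with an identity map is elementary. A \emph{tower} is a finite composition of elementary maps. Thus Cartesian products of towers are towers.

Let $\pi(z,w)=z$ and $\Gamma=\{(z,w):|w|\le1+\|z\|\}$.

\begin{claim}\label{cl:lift}
For each tower $\Phi$ there are automorphisms $A_\nu$ of $\C^{n+1}$ and a constant $c'>0$ such that:
\begin{enumerate}[\rm({C}1)]
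\item $A_\nu(z,w)\to(\Phi(z),0)$ uniformly on compact sets;
\item $A_\nu(\Gamma)\subset\Gamma$ for all $\nu$;
\item $1+\|\pi A_\nu(z,w)\|\ge c'(1+\|z\|)$ on $\Gamma$, for all $\nu$.
\end{enumerate}
In particular, $\Phi$ is proper.
\end{claim}
\begin{proof}
The three properties together are preserved by composition, so we may suppose that $\Phi$ is elementary. For $\nu\ge2/c$ put
$$A_\nu(z,w)=\bigl(\Psi(z,w/\nu),\ z_l/\nu\bigr).$$
By (B1) this is an automorphism, and (C1) is clear. If $(z,w)\in\Gamma$ and $\|z\|\ge1/c$, then $|w/\nu|\le c\|z\|$, and (B2) gives (C3) with $c'=c/2$. If $\|z\|\le1/c$, the same inequality is trivial. Finally, $|z_l|/\nu\le c'\|z\|$, so (C3) implies (C2).
\end{proof}

\subsubsection{A tower adapted to the domain}
\begin{claim}\label{cl:pair}
Given $a,\rho,\eta>0$, there are $\rho'>\rho$ and an integer $m_0\geq 1$ with the following property. For every large multiple $m$ of $m_0$ there are polynomials $p,q$, with $\deg q<\deg p$, such that $H=\max(|p|,|q|)$ satisfies:
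\begin{enumerate}[\rm({D}1)]
\item $H\ge1/2$ on $\C$;
\item $\bigl|\frac1m\log H(\zeta)-|\zeta|^a\bigr|\le\eta$ for $|\zeta|\le\rho'$;
\item $|q|\le|p|/2$ for $|\zeta|\ge\rho$.
\end{enumerate}
\end{claim}
\begin{proof}
Approximate the convex function $e^{as}$ on $(-\infty,\log\rho]$, with uniform error less than $\eta/3$, by
$$G(s)=\max_{0\le j\le J}(\kappa_js+\beta_j),\qquad 0=\kappa_0<\kappa_1<\dots<\kappa_J,\quad\beta_0=0.$$
We can arrange that the $\kappa_j$ are rational, that $J\geq 2$ is even, that each line gives the maximum on a nondegenerate interval, and that all corners lie to the left of $\log\rho$. The error is less than $\eta/2$ up to $\log\rho'$, for some $\rho'>\rho$. Let $m_0$ be a common denominator of the $\kappa_j$, and put
$$p=\sum_{j\text{ even}}e^{m\beta_j}\zeta^{m\kappa_j},\qquad q=\sum_{j\text{ odd}}e^{m\beta_j}\zeta^{m\kappa_j}.$$
Where the $j$-th line gives the maximum, the other lines of the same parity lie below $G$ by a fixed positive amount. For $s\ge\log\rho$, so do all the lines except the last. Hence, for large $m$, we have (D3) and
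$$\tfrac12e^{mG(\log|\zeta|)}\le H(\zeta)\le(J+1)e^{mG(\log|\zeta|)}.$$
This gives (D2), and also (D1) because $G\ge0$.
\end{proof}

Identify $b\in\C^r$ with the polynomial $b_0+b_1\lambda+\dots+b_{r-1}\lambda^{r-1}$. Given $p,q$ as in Claim \ref{cl:pair} and a polynomial $g$ with $\deg g>\deg p$, define $\hat b\in\C^{r+1}$ by
\begin{equation}\label{eq:step}
\hat b=b\cdot\bigl(p(\zeta)+q(\zeta)\lambda\bigr)+g(\zeta)\lambda^r.
\end{equation}

\begin{claim}\label{cl:step}
Let $\gamma=\max_{\D_\rho}|g|$. There is $C$, depending only on $r$, such that:
\begin{enumerate}[\rm({E}1)]
\item $\|\hat b\|\le2H(\zeta)\|b\|+\gamma$ if $|\zeta|\le\rho$;
\item $H(\zeta)\|b\|\le C(\|\hat b\|+\gamma)$ for all $\zeta$;
\item $|g(\zeta)|\le2\|\hat b\|$ if $|\zeta|\ge\rho$.
\end{enumerate}
Moreover, $(b,\zeta)\mapsto\hat b$ is an elementary map of $\C^{r+1}$.
\end{claim}
\begin{proof}
Property (E1) is clear. A product of nonzero polynomials is nonzero, so compactness gives $H\|b\|\le C\|b\cdot(p+q\lambda)\|$. This proves (E2) for $|\zeta|\le\rho$. Let $|\zeta|\ge\rho$. We have $\hat b_j=pb_j+qb_{j-1}$ for $j<r$, with $b_{-1}=0$, and $\hat b_r=qb_{r-1}+g$. Choosing $j$ with $|b_j|=\|b\|$ and using (D3), we get $\|\hat b\|\ge|p|\,\|b\|/2$. This completes (E2), and the formula for $\hat b_r$ now gives (E3).

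For the last assertion let $d=\deg p$, and consider the linear form
$$\ell(e)=\sum_{j=0}^re_j(-p)^jq^{r-j},\qquad e=e_0+\dots+e_r\lambda^r.$$
It vanishes on the multiples of $p+q\lambda$. Since $p$ and $q$ are coprime, there is $e$ with coefficients in $\C[\zeta]$ and $\ell(e)=1$. By subtracting multiples of $\lambda^j(p+q\lambda)$, for $j=0,\dots,r-1$ in turn, we arrange that $\deg e_j<d$ for $j<r$. The equation $\ell(e)=1$ then forces $\deg e_r<d$.

For each $\zeta$, the linear map $(b,w)\mapsto b\cdot(p+q\lambda)+we$ is injective, as one sees by applying $\ell$. Its determinant is a polynomial in $\zeta$ without zeros, hence constant. So $\Psi=\hat b+we$ satisfies (B1), with $z=(b,\zeta)$ and $z_l=\zeta$.

Next, $H$ is comparable to $(1+|\zeta|)^d$ and $\deg g>d$. By (E2) and (E3) there is $c_1>0$ such that $\|\hat b\|\ge c_1\|z\|(1+|\zeta|)^d$ when $\|z\|$ is large. On the other hand, $\|we\|\le C_1|w|(1+|\zeta|)^d$ for a constant $C_1$. Thus (B2) holds for small $c$.
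\end{proof}

\begin{claim}\label{cl:shape}
For every compact set $L$ in a model domain $X$ there is a tower $\Phi$ with $L\subset\{\|\Phi\|<1\}$ and $\{\|\Phi\|\le1\}\subset X$.
\end{claim}
\begin{proof}
By taking products, we reduce to $X=\mathcal E\subset\C\times\C^k$. Choose $\rho,\eta>0$ such that
\begin{equation}\label{eq:margin}
|\zeta_i|\le\rho\quad(1\le i\le k),\qquad \re\tau\ge S(\zeta)+(2k+5)\eta\qquad\text{on }L.
\end{equation}
Take $\rho'$ and $m_0$ for which Claim \ref{cl:pair} holds with each of the exponents $a_i$. For an integer $\Lambda\geq 1$ put
$$\tau_0=(k+3)\eta,\qquad u(\tau)=\Lambda\log\Bigl|1-\frac{\tau-\tau_0}{\Lambda}\Bigr|.$$
Fix $\Lambda$ so large that:
\begin{enumerate}[({F}1)]
\item $u(\tau)\le\tau_0+\eta-\re\tau$ on $L$;
\item $\Lambda(1-e^{-B/\Lambda})\ge B-\eta$ whenever $|B|\le(k+1)\eta+\sum_i(\rho')^{a_i}$.
\end{enumerate}

Let $m$ be a large multiple of $m_0$, and let $p_i,q_i,H_i$ correspond to $a_i$. Let $H_*\ge1$ bound all the $H_i$ on $\D_{\rho'}$. Fix $\rho''\in(\rho,\rho')$ and put $g(\zeta)=(\zeta/\rho'')^\mu$. The integer $\mu$ is chosen last. It exceeds all the $\deg p_i$, and it is so large that $\gamma=(\rho/\rho'')^\mu$ satisfies $(k+1)(2H_*)^k\gamma\le1/2$.

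Start with $b^0=\bigl(1-\frac{\tau-\tau_0}\Lambda\bigr)^{\Lambda m}$, so that $|b^0|=e^{mu}$. Let $b^i\in\C^{i+1}$ be obtained from $(b^{i-1},\zeta_i)$ by \eqref{eq:step}, using $p_i,q_i,g$. By Claim \ref{cl:step}, the map $\Phi(\tau,\zeta)=b^k$ is a tower. Below, $H_i$ stands for $H_i(\zeta_i)$.

On $L$, properties (E1), (D2), (F1) and \eqref{eq:margin} give
$$\|\Phi\|\le2^ke^{mu}\prod_iH_i+\tfrac12\le2^ke^{m(u+S+k\eta)}+\tfrac12\le2^ke^{-m\eta}+\tfrac12,$$
which is less than $1$ for large $m$.

Conversely, suppose that $\|\Phi(\tau,\zeta)\|\le1$. By (D1) and (E2), all the $\|b^i\|$ are bounded by a constant depending only on $k$. If $\mu$ is large, (E3) then forces $|\zeta_i|\le\rho'$ for every $i$. Put $D_i=\|b^i\|\prod_{l>i}H_l$. Since $\gamma H_*^k\le1$, (E2) gives $D_{i-1}\le C(D_i+1)$. As $D_k\le1$, the number $D_0=e^{mu}\prod_iH_i$ is bounded by a constant depending only on $k$. For large $m$, (D2) yields
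$$u(\tau)\le-B,\qquad\text{where } B=S(\zeta)-(k+1)\eta.$$
Hence $1-(\re\tau-\tau_0)/\Lambda\le e^{-B/\Lambda}$. By (F2), we conclude that $\re\tau\ge\tau_0+B-\eta=S(\zeta)+\eta$, so $(\tau,\zeta)\in\mathcal E$.
\end{proof}

\subsubsection{Defining the automorphism $\theta$}
Take $\Phi$ from Claim \ref{cl:shape}. Since $\Phi$ is proper, there is $\delta>0$ such that $\|\Phi\|\le1-2\delta$ on $L$ and the compact set $L'=\{\|\Phi\|\le1+2\delta\}$ lies in $X$. Let $A=A_\nu$ be given by Claim \ref{cl:lift}. For large $\nu$,
\begin{equation}\label{eq:sep}
\|\pi A\|\le1-\delta\ \text{ on }L\times\D_T,\qquad\|\pi A(z,0)\|\ge1+\delta\ \text{ for }z\notin L'.
\end{equation}
The second inequality follows from (C3) when $\|z\|$ is large, and from (C1) for the remaining $z$.

Let $\sigma_m$ act on $\C^n\times\C$ with the variables ordered as $(w,z_1,\dots,z_n)$, and put
$$\theta=A^{-1}\circ\sigma_m\circ A.$$
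By the first part of \eqref{eq:sep}, (c.1) holds for large $m$. If $z\notin L'$, the point $(y,v)=A(z,0)$ lies in $\Gamma$ by (C2), and $s=\|y\|\ge1+\delta$. Choose $i$ with $|y_i|=s$. The coordinate of $\sigma_m(y,v)$ which contains $y_i^m$ has modulus at least $s^m-s-1$. This tends to infinity with $m$, uniformly for $s\ge1+\delta$. Since $A^{-1}$ is proper, (c.2) holds for large $m$. \qed

\section{Proof of the main Theorems}
We treat immersions of arbitrary Stein manifolds first, and then embeddings of model domains.

\begin{theorem}\label{th:imm}
Let $X$ be a Stein manifold, $N>\dim X$, and $f:X\to\C^N$ a holomorphic immersion. For every compact set $L\subset X$ and every $\varepsilon>0$ there is a proper holomorphic immersion $F:X\to\C^N$ with $\|F-f\|<\varepsilon$ on $L$.
\end{theorem}
\begin{proof}
The holomorphic immersions form a $G_\delta$ subset of the Fr\'echet space $\cO(X)^N$, and hence a Baire space. Given a compact set $K$ and $R>0$, consider the immersions $(x,t)$ with the property:
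\begin{itemize}
\item[$(*)$] there is an open set $P$, with $K\subset P\Subset X$, such that $\|x\|>R$ on $\partial P$.
\end{itemize}
They form an open set. It is dense by Lemma \ref{lem:push}, applied with larger convex sets and larger values of $R$. By Baire's theorem, there is an immersion $(x,t_0)$ which is $\varepsilon/2$-close to $f$ on $L$ and satisfies $(*)$ for all $K$ and $R$.

By $(*)$, every connected component of a fiber of $x$ is a compact analytic set, hence a point. So $x$ has discrete fibers. Also by $(*)$, we can choose increasing numbers $R_j\to\infty$ and compact sets $E_j$, $j\geq 0$, such that $E_j$ is a relatively open subset of $\{\|x\|\le R_j\}$ and
$$L\subset E_0,\qquad E_j\subset\operatorname{Int}E_{j+1},\qquad\bigcup_jE_j=X.$$
Each $E_j$ is convex. The set
$$T_j=\bigl(E_{j+1}\cap\{\|x\|\le R_j\}\bigr)\setminus E_j$$
is compact and disjoint from $E_j$, and $E_j\cup T_j=E_{j+1}\cap\{\|x\|\le R_j\}$ is convex.

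Assume that $\varepsilon<1$. Applying Lemma \ref{lem:def} to the sets $E_j\cup T_j$, we construct recursively functions $t_{j+1}=t_j+\psi_j$ such that:
\begin{enumerate}[({G}1$_j$)]
\item $|\psi_j|<2^{-j-2}\varepsilon$ on $E_j$;
\item $|t_{j+1}|>j+1$ on $T_j$;
\item $d\psi_j=0$ on $\ker dx$.
\end{enumerate}
By (G1), the $t_j$ converge to some $t\in\cO(X)$. The map $F=(x,t)$ has the following properties.
\begin{itemize}
\item $\|F-f\|<\varepsilon$ on $L$, by (G1).
\item $F$ is an immersion, because $dt=dt_0$ on $\ker dx$ by (G3).
\item $F$ is proper. Indeed, let $p\in E_{j+1}\setminus E_j$. Either $\|x(p)\|>R_j$, or $p\in T_j$. In the second case, (G1) and (G2) give $|t(p)|>j$.\qedhere
\end{itemize}
\end{proof}

In the next construction the last two coordinates exchange their roles at every step.

\begin{theorem}\label{th:emb}
Let $X\subset\C^n$ be a model domain, $L\subset X$ a compact set, and $\varepsilon>0$. There is a proper holomorphic embedding $F:X\to\C^{n+2}$ with $\|F(z)-(z,0,0)\|<\varepsilon$ on $L$.
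\end{theorem}
\begin{proof}
Write the points of $\C^{n+2}$ as $(z,u,v)\in\C^n\times\C\times\C$. We construct automorphisms $\Theta_j$ of $\C^{n+2}$, compact sets $L_j\subset M_j\subset X$, and numbers $\varepsilon_j>0$, for $j\ge0$. With $F_j(z)=\Theta_j(z,0,0)$, they will satisfy:
\begin{enumerate}[({H}1$_j$)]
\item $\|\Theta_j(z,u,0)\|\ge j$ for all $z\in\C^n\setminus L_j$ and all $u\in\C$;
\item $L_j\cup M_{j-1}\subset\operatorname{Int}M_j$, and the $M_j$ exhaust $X$;
\item $\varepsilon_j<\varepsilon_{j-1}/2$, and every holomorphic map $X\to\C^{n+2}$ which is $2\varepsilon_j$-close to $F_j$ on $M_j$ is an injective immersion on $M_{j-1}$;
\item $\|F_{j+1}-F_j\|<\varepsilon_j$ on $M_j$;
\item $\|F_{j+1}\|\ge j$ on $\C^n\setminus M_j$.
\end{enumerate}
Start with $\Theta_0=\id$, $L_0=M_{-1}=L$ and $\varepsilon_{-1}=\min(\varepsilon,1)$.

Suppose that $\Theta_j$ and $L_j$ are given. Choose $M_j$ as in (H2$_j$), containing the $j$-th member of a fixed exhaustion of $X$. Since $F_j$ is an embedding, we can choose $\varepsilon_j$ as in (H3$_j$). Let $K$ be the closure of
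$$\{(z,u):\|\Theta_j(z,u,0)\|<j\}.$$
It is compact, and by (H1$_j$) it lies in $L_j\times\D_T$ for some $T>0$. Choose $R$ such that $\|\Theta_j(y)\|\ge j+1$ whenever $\|y\|>R$. Apply Lemma \ref{lem:aut} to $M_j$, $T$, $R$ and a small tolerance. We obtain an automorphism $\theta$ of $\C^{n+1}$ and a compact set $L_{j+1}\subset X$. Define
$$\Theta_{j+1}(z,u,v)=\Theta_j\bigl(\theta(z,v),u\bigr).$$
If $z\notin L_{j+1}$, then $\|(\theta(z,0),u)\|>R$ for every $u$, by (c.2). This proves (H1$_{j+1}$). Moreover,
$$F_{j+1}(z)=\Theta_j(\theta(z,0),0).$$
So (c.1) gives (H4$_j$) if the tolerance is small. It also gives $\theta^{-1}(K)\subset M_j\times\C$. Hence $\theta(z,0)\notin K$ for $z\notin M_j$, which proves (H5$_j$).

By (H3) and (H4), the $F_j$ converge on $X$ to a holomorphic map $F$ with $\|F-F_j\|<2\varepsilon_j<1$ on $M_j$. Thus $F$ is an injective immersion, and it is $\varepsilon$-close to $F_0$ on $L$. By (H5$_j$), we have $\|F\|\ge j-1$ on $M_{j+1}\setminus M_j$. Therefore $F$ is proper.
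\end{proof}

Combining Theorems \ref{th:GE} and \ref{th:imm}, we see that the existence of proper immersions is a purely topological question.

\begin{corollary}\label{co:h}
Let $X$ be a Stein manifold of dimension $n$ and let $N>n$. Then $X$ has a proper holomorphic immersion into $\C^N$ if and only if its complex cotangent bundle is spanned by $N$ continuous sections. In particular, every domain of holomorphy in $\C^n$ immerses properly in $\C^{n+1}$.
\end{corollary}

A Stein manifold of dimension $n$ has the homotopy type of a CW complex of dimension at most $n$. On such a complex, every complex vector bundle of rank $n$ is spanned by $n+[n/2]$ sections. This number exceeds $n$ when $n\ge2$. Together with Forster's examples \cite{Fo}, this determines the optimal dimension.

\begin{corollary}\label{co:opt}
For $n\ge2$, the least $N$ such that every Stein manifold of dimension $n$ admits a proper holomorphic immersion into $\C^N$ is $[3n/2]$.
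\end{corollary}

Finally, Theorem \ref{th:emb} has the following consequence, which contains Theorem B.

\begin{corollary}\label{co:ball}
Every finite product of domains $\{|z_0|^2+|z_1|^{a_1}+\dots+|z_k|^{a_k}<1\}$, with $k\geq 0$ and $a_i>0$, of total dimension $n$, is biholomorphic to a closed complex submanifold of $\C^{n+2}$.
\end{corollary}

\begin{thebibliography}{99}
\bibitem{AD} E. Abakumov and E. Doubtsov, Moduli of holomorphic functions and logarithmically convex radial weights, Bull. London Math. Soc. 47 (2015), 519--532.
\bibitem{BP} E. Bedford and V. Pambuccian, Dynamics of shift-like polynomial diffeomorphisms of $\C^N$, Conform. Geom. Dyn. 2 (1998), 45--55.
\bibitem{Bi} E. Bishop, Mappings of partially analytic spaces, Amer. J. Math. 83 (1961), 209--242.
\bibitem{Do} A. Dor, Proper holomorphic maps between balls in one co-dimension, Ark. Mat. 28 (1990), 49--100.
\bibitem{DF} B. Drinovec Drnov\v sek and F. Forstneri\v c, Strongly pseudoconvex domains as subvarieties of complex manifolds, Amer. J. Math. 132 (2010), 331--360.
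\bibitem{EG} Y. Eliashberg and M. Gromov, Embeddings of Stein manifolds of dimension $n$ into the affine space of dimension $3n/2+1$, Ann. of Math. 136 (1992), 123--135.
\bibitem{Fo} O. Forster, Plongements des vari\'et\'es de Stein, Comment. Math. Helv. 45 (1970), 170--184.
\bibitem{F1} F. Forstneri\v c, \emph{Stein Manifolds and Holomorphic Mappings}, 2nd ed., Springer, 2017.
\bibitem{F2} F. Forstneri\v c, Holomorphic embeddings and immersions of Stein manifolds: a survey, in \emph{Geometric Complex Analysis}, Springer, 2018.
\bibitem{Gl} J. Globevnik, On Fatou-Bieberbach domains, Math. Z. 229 (1998), 91--106.
\bibitem{Gr} M. Gromov, \emph{Partial Differential Relations}, Springer, 1986.
\bibitem{GE} M. Gromov and Y. Eliashberg, Nonsingular mappings of Stein manifolds, Funct. Anal. Appl. 5 (1971), 156--157.
\bibitem{Ho} L. H\"ormander, \emph{An Introduction to Complex Analysis in Several Variables}, 3rd ed., North-Holland, 1990.
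\bibitem{MM} F. Mart\'{\i}n and S. Morales, Complete proper minimal surfaces in convex bodies of $\mathbb R^3$, Duke Math. J. 128 (2005), 559--593.
\bibitem{Nad} S. B. Nadler, \emph{Continuum Theory: An Introduction}, Marcel Dekker, 1992.
\bibitem{Na} R. Narasimhan, Imbedding of holomorphically complete complex spaces, Amer. J. Math. 82 (1960), 917--934.
\bibitem{RU} W. Ramey and D. Ullrich, Bounded mean oscillation of Bloch pull-backs, Math. Ann. 291 (1991), 591--606.
\bibitem{Sc} J. Sch\"urmann, Embeddings of Stein spaces into affine spaces of minimal dimension, Math. Ann. 307 (1997), 381--399.
\bibitem{St} J.-L. Stehl\'e, Plongements du disque dans $\C^2$, in \emph{S\'eminaire Pierre Lelong 1970--1971}, Lecture Notes in Math. 275, Springer, 1972.
\end{thebibliography}
\end{document}
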